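\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cL}{\mathcal L}
\newcommand{\GV}{\mathrm{GV}}

\begin{document}

\title[Stabilizer codes in prime dimension]{Stabilizer Codes beyond the Quantum Gilbert--Varshamov Bound in Large Prime Dimension}
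\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum Gilbert--Varshamov bound gives the asymptotic parameters of a random stabilizer code of local dimension $q$. Algebraic curves are known to give better codes when $q$ is a large square, but the published constructions do not reach this bound when $q$ is prime. We prove that the bound is not tight for stabilizer codes of any sufficiently large prime dimension $p$.

More precisely, for every length $n$ and every $0\le k\le n$ there is a pure $[[n,k,d]]_p$ stabilizer code with
\[
k+2d\ \ge\ \Bigl(1-\frac{0.68}{\log_2p}\Bigr)n .
\]
This exceeds the quantum Gilbert--Varshamov bound at every rate between $0$ and $0.63$. The proof combines pro-$2$ towers of function fields, in which the Frobenius relations lie deep in the Zassenhaus filtration, with a count of erasure patterns by divisor classes.
\end{abstract}

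\maketitle

\section{Introduction and main statements}

Let $q$ be a prime power. An $[[n,k,d]]_q$ quantum code is a subspace of $(\mathbb C^q)^{\otimes n}$ of dimension $q^k$ and minimum distance $d$. Stabilizer codes are the quantum codes that come from self-orthogonal subspaces of a finite symplectic space \cite{CRSS,AK,KKKS}. We recall the definition in Section~\ref{sec:codes}. For $0\le k\le n$, let $d_q(n,k)$ be the largest minimum distance of a pure stabilizer code of length $n$ and dimension $q^k$. The quantum Singleton bound states that
\[
k+2d_q(n,k)\le n+2 .
\]

The basic existence result is the quantum Gilbert--Varshamov bound \cite{CRSS,AK,FM,JX}. Let $H(\delta)=-\delta\log_2\delta-(1-\delta)\log_2(1-\delta)$ and put
\begin{equation}\label{eq:GV}
R_{\GV}(q,\delta)=1-\delta\log_q(q^2-1)-\frac{H(\delta)}{\log_2q}.
\end{equation}
On the interval $[0,1/2]$ this function decreases strictly from $1$ to a negative value. For $0\le R<1$, let $\delta_{\GV}(q,R)$ be the point of that interval at which it equals $R$. The bound says that
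\begin{equation}\label{eq:GVbound}
\liminf_{n\to\infty}\frac{d_q(n,\lfloor Rn\rfloor)}{n}\ \ge\ \delta_{\GV}(q,R).
\end{equation}
A central asymptotic problem is to decide for which $q$ this can be improved. Yuan and Zhu \cite{YZ} recently gained a factor of order $n$ in the underlying counting inequality for every $q$. Such a factor does not change \eqref{eq:GVbound}.

Asymptotic improvements come from curves with many rational points, as they do for classical codes \cite{TVZ}. Let $A(q)$ be the Ihara constant, the limit superior of the number of rational points divided by the genus, for curves over $\F_q$ of growing genus. After the work of Ashikhmin, Litsyn and Tsfasman \cite{ALT}, Chen, Ling and Xing \cite{CLX}, and Matsumoto \cite{Mat}, it was shown by Feng, Ling and Xing \cite{FLX} that there are quantum codes of relative distance $\delta$ and rate
\begin{equation}\label{eq:FLX}
R\ \ge\ 1-2\delta-\frac{2}{A(q)} .
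\end{equation}
If $q$ is a square, then $A(q)\ge\sqrt q-1$ \cite{Ihara,TVZ}, and \eqref{eq:FLX} improves on \eqref{eq:GV} at some rates once $q\ge19^2$. The towers of \cite{BBGS} give an improvement for the other large non-prime $q$.

For a prime $p$ the situation is different. An improvement through \eqref{eq:FLX} requires $A(p)$ to be larger than about $2\log_2p$, while Serre's class field towers give $A(p)\ge(\log_2p)/96$ \cite{Serre}. One can embed a code of smaller, square local dimension in $(\mathbb C^p)^{\otimes n}$, but this does not preserve the stabilizer structure. So these results leave open whether stabilizer codes of prime dimension can exceed \eqref{eq:GVbound}.

In this paper we show that they can, for every sufficiently large prime. The codes are obtained from the following criterion.

\begin{theorem}[Class number criterion]\label{thm:criterion}
Let $K/\F_q$ be a function field with at least $n+1$ rational places and with class number $h$. Then for every $0\le k\le n$,
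\[
k+2d_q(n,k)\ \ge\ n-\log_qh .
\]
\end{theorem}

We apply it to function fields built from tamely ramified pro-$2$ towers. This gives our main result, which holds for all lengths. Here $e$ is the base of the natural logarithm.

\begin{theorem}\label{thm:main}
Let $c>e/4=0.6795\cdots$. There is a number $q_0(c)$ such that for every odd prime power $q\ge q_0(c)$, every $n\ge1$ and every $0\le k\le n$,
\[
k+2d_q(n,k)\ \ge\ \Bigl(1-\frac{c}{\log_2q}\Bigr)n .
\]
For $c=0.92$ one may take $q_0=2^{2^{17}}$.
\end{theorem}

\begin{corollary}\label{cor:GV}
For every sufficiently large prime $p$ and every $R\in[0,0.63]$,
\[
\liminf_{n\to\infty}\frac{d_p(n,\lfloor Rn\rfloor)}{n}\ >\ \delta_{\GV}(p,R).
\]
For $R\in[0,0.3]$ this holds for every prime $p>2^{2^{17}}$.
\end{corollary}

These are existence statements for very large primes. They say nothing about qubits.

The proofs build on several earlier ideas. The use of $2$-towers over the projective line, with split points found by a pigeonhole argument, goes back to Serre \cite{Serre}. Hajir, Maire and Ramakrishna \cite{HMR} make primes split in towers of number fields by adding Frobenius elements of large Zassenhaus degree as relations. Ma, Xing and Xing \cite{MXX} weight relations by their Zassenhaus degree in towers of function fields. Counting divisor classes to improve algebraic geometry codes is due to Vl\u adu\c t \cite{Vladut} and Xing \cite{Xing}. Our codes are spaces of sections of vector bundles of rank two, and the advantage of stable bundles for classical codes was observed by Savin \cite{Savin}. Symplectic self-orthogonality comes from the residue theorem, as in \cite{Mat}.

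The paper is organized as follows. Section~\ref{sec:zass} collects the facts on pro-$2$ groups that we need. Section~\ref{sec:towers} constructs the function fields. Section~\ref{sec:codes} proves Theorem~\ref{thm:criterion}. Section~\ref{sec:bounds} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:GV}, and compares them with the earlier bounds.

\section{The Zassenhaus filtration of a free pro-\texorpdfstring{$2$}{2} group}\label{sec:zass}

Let $F$ be the free pro-$2$ group of rank $r$, and let $I$ be the augmentation ideal of $\F_2[[F]]$. The \emph{Zassenhaus filtration} of $F$ consists of the subgroups
\[
D_jF=\{\sigma\in F:\ \sigma-1\in I^j\},\qquad j\ge1 .
\]
They are open and characteristic, $D_1F=F$, and $D_2F$ is the Frattini subgroup. We use the Golod--Shafarevich theorem in the following form.

\begin{theorem}[{\cite[Theorem 3.1]{Ershov}}]\label{thm:GS}
Let $\rho_1,\dots,\rho_v\in F$, with $\rho_i\in D_{j_i}F$. Suppose that
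\[
1-r\tau+\sum_{i=1}^v\tau^{j_i}<0
\]
for some $\tau\in(0,1)$. Then the quotient of $F$ by the closed normal subgroup generated by $\rho_1,\dots,\rho_v$ is infinite.
\end{theorem}

We also need the index of $D_\ell F$. Define $b(r,\ell)$ by
\[
[F:D_\ell F]=2^{b(r,\ell)} .
\]

\begin{lemma}\label{lem:index}
We have $b(r,3)=r(r+3)/2$. For fixed $\ell\ge2$ and $r\to\infty$,
\[
b(r,\ell)=(1+o(1))\,\frac{r^{\ell-1}}{\ell-1}.
\]
\end{lemma}

\begin{proof}
Put $c_j=\dim_{\F_2}D_jF/D_{j+1}F$, so that $b(r,\ell)=c_1+\dots+c_{\ell-1}$. The theorem of Jennings and Lazard (see \cite{MRT}) gives the identity of power series
\[
\prod_{j\ge1}(1+X^j)^{c_j}=\sum_{j\ge0}\dim_{\F_2}(I^j/I^{j+1})\,X^j=\frac1{1-rX}.
\]
Taking logarithms and comparing the coefficients of $X^j$, we get
\[
\sum_{i\mid j}(-1)^{j/i-1}\,i\,c_i=r^j .
\]
Hence $c_1=r$ and $c_2=r(r+1)/2$. By induction on $j$ we also get $c_j=r^j/j+O_j(r^{j/2})$. Both assertions follow.
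\end{proof}

\section{Tame towers and function fields of small genus}\label{sec:towers}

Throughout this section $q$ is odd. When we speak of a function field over $\F_q$, its full constant field is $\F_q$. For integers $r\ge2$ and $\ell\ge3$, put
\begin{equation}\label{eq:parameters}
\tau=\frac{\ell}{(\ell-1)r},\qquad
\theta=\Bigl(\frac1{\ell-1}-(2r+1)\tau^2\Bigr)\tau^{-\ell},\qquad
t=\lceil\theta\rceil,\qquad b=b(r,\ell).
\end{equation}

\begin{definition}
The pair $(r,\ell)$ is \emph{admissible} for $q$ if $\theta>0$ and $q\ge2^b\,r^{r+\ell}$.
\end{definition}

Fix an admissible pair. We have $0<\tau<1$. Since $r\tau-1=1/(\ell-1)$ and $t-1<\theta$, we have
\begin{equation}\label{eq:GSpoly}
1-r\tau+(2r+1)\tau^2+(t-1)\tau^\ell<0 .
\end{equation}
Also $\theta\le r^\ell/2$ and $r^\ell\ge2r+2$, so that
\begin{equation}\label{eq:tbound}
1\le t\le r^\ell-r .
\end{equation}
Choose distinct elements $s_1,\dots,s_r\in\F_q$ and let $S=\{\infty,s_1,\dots,s_r\}$. We identify the rational places of $\F_q(x)$ with $\F_q\cup\{\infty\}$.

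\subsection{Frobenius relations of large degree}

\begin{proposition}\label{prop:tower}
Let $U\subseteq\F_q\setminus S$ have at least $2^bt$ elements. There is a subset $T\subseteq U$ with $|T|=t$ that has the following property. For every $j\ge0$ there is a Galois extension $K_j/\F_q(x)$ of degree $2^j$ in which all places of $T$ split completely, and
\[
g(K_j)\le1+2^j\,\frac{r-3}{4}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. The Galois group.}
Let $\Omega$ be the maximal pro-$2$ extension of $\overline{\F}_q(x)$ unramified outside $S$. It is Galois over $\F_q(x)$. Put
\[
\Pi=\Gal(\Omega/\F_q(x)),\qquad F=\Gal(\Omega/\overline{\F}_q(x)),
\]
so that $\Pi/F\cong\widehat{\Z}$. Since $q$ is odd, Grothendieck's theorem \cite[Expos\'e XIII, Corollaire 2.12]{SGA1} applies. It says that $F$ is the pro-$2$ group on generators $\sigma_0,\dots,\sigma_r$ with the single relation $\sigma_0\sigma_1\cdots\sigma_r=1$, where the $\sigma_i$ generate inertia groups above the $r+1$ places of $S$. In particular, $F$ is free on $\sigma_1,\dots,\sigma_r$.

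By Kummer theory, the fixed field of $D_2F$ is
\[
\overline{\F}_q\bigl(x,\sqrt{x-s_1},\dots,\sqrt{x-s_r}\bigr).
\]
This field is abelian over $\F_q(x)$. Therefore
\begin{equation}\label{eq:commutator}
[\Pi,F]\subseteq D_2F .
\end{equation}

\emph{Step 2. The choice of $T$.}
For each $a\in U$, choose a Frobenius element $\varphi_a\in\Pi$ at a place of $\Omega$ above $a$. All the $\varphi_a$ act on $\overline{\F}_q$ as the $q$-th power map, so they lie in one coset of $F$. That coset is a union of $2^b$ cosets of $D_\ell F$, which is normal in $\Pi$. By the pigeonhole principle there is a set $T\subseteq U$ with $|T|=t$ such that
\[
\varphi_a\varphi_{a'}^{-1}\in D_\ell F\qquad\text{for all }a,a'\in T .
\]
Fix $a_0\in T$ and write $\varphi=\varphi_{a_0}$.

\emph{Step 3. An infinite quotient.}
Let $G$ be the quotient of $F$ by the closed normal subgroup generated by the elements
\begin{enumerate}[label=\textup{(\roman*)}]
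\item $\sigma_i^2$, for $0\le i\le r$;
\item $\varphi\sigma_i\varphi^{-1}\sigma_i^{-1}$, for $1\le i\le r$;
\item $\varphi_a\varphi^{-1}$, for $a\in T\setminus\{a_0\}$.
\end{enumerate}
By \eqref{eq:commutator}, the $2r+1$ elements in (i) and (ii) lie in $D_2F$. The $t-1$ elements in (iii) lie in $D_\ell F$. By \eqref{eq:GSpoly} and Theorem~\ref{thm:GS}, the group $G$ is infinite.

Let $\pi\colon F\to G$ be the projection. By (ii), the continuous homomorphisms $\pi$ and $\sigma\mapsto\pi(\varphi\sigma\varphi^{-1})$ agree on $\sigma_1,\dots,\sigma_r$, so they are equal. The closed subgroup $\overline{\langle\varphi\rangle}$ is procyclic and maps onto $\widehat\Z$. It therefore maps isomorphically onto $\widehat\Z$, and $\Pi=F\rtimes\overline{\langle\varphi\rangle}$. It follows that $\pi$ extends to a continuous surjection $\pi\colon\Pi\to G$ with $\pi(\varphi)=1$. By (iii), we have $\pi(\varphi_a)=1$ for all $a\in T$.

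\emph{Step 4. The fields $K_j$.}
An infinite pro-$2$ group has an open normal subgroup of index $2^j$ for each $j\ge0$. Choose one in $G$, and let $K_j$ be the fixed field of its inverse image in $\Pi$. The places of $T$ split completely in $K_j$. In particular, $\F_q$ is the full constant field of $K_j$. The extension is unramified outside $S$, and by (i) its ramification indices are at most $2$. The ramification is tame, so the Hurwitz formula gives
\[
2g(K_j)-2\le2^j\Bigl(-2+\frac{r+1}{2}\Bigr).
\]
This is the stated bound.
\end{proof}

\subsection{Filling the gaps between the layers}

The number of split places doubles from one layer to the next. To obtain codes of every length, we compose the layers with extensions of small odd degree.

\begin{lemma}\label{lem:polynomial}
For $1\le m\le q$ there is a monic polynomial $f\in\F_q[y]$ of degree $m$ such that $f-a$ has $m$ distinct roots in $\F_q$ for at least $q/m^m$ elements $a\in\F_q$.
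\end{lemma}

\begin{proof}
There are $\binom qm\ge(q/m)^m$ monic polynomials of degree $m$ with $m$ distinct roots in $\F_q$. Up to the addition of a constant, there are $q^{m-1}$ monic polynomials of degree $m$. Now apply the pigeonhole principle.
\end{proof}

\begin{proposition}\label{prop:allN}
Let $(r,\ell)$ be admissible for $q$, and put
\begin{equation}\label{eq:kappa}
\kappa=\frac{(r+1)(r+2)}{4r\theta}.
\end{equation}
For every $N\ge1$ there is a function field over $\F_q$ with at least $N$ rational places and genus at most $\kappa N$.
\end{proposition}

\begin{proof}
Let $\nu=m2^j$, where $m$ is odd and $m\le r$. We first construct a function field $K$ with
\begin{equation}\label{eq:nu}
\text{at least }\nu t\text{ rational places}\qquad\text{and}\qquad g(K)\le\nu\,\frac{r+1}{4}.
\end{equation}

Take $f$ of degree $m$ as in Lemma~\ref{lem:polynomial}. Let $U$ be the set of $a\in\F_q\setminus S$ for which $f-a$ has $m$ distinct roots in $\F_q$. By admissibility and \eqref{eq:tbound},
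\[
|U|\ge\frac q{r^r}-r\ge2^br^\ell-r\ge2^bt .
\]
Let $T$ and $K_j$ be given by Proposition~\ref{prop:tower}, and let $y$ satisfy $f(y)=x$. The extension $\F_q(y)/\F_q(x)$ is separable of degree $m$, and the places of $T$ split completely in it.

Put $K=K_j\,\F_q(y)$. Since $m$ is odd, $[K:\F_q(x)]=\nu$. The places of $T$ split completely in the compositum $K$. Hence $K$ has full constant field $\F_q$ and at least $\nu t$ rational places. Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti}, applied to the subfields $K_j$ and $\F_q(y)$ of indices $m$ and $2^j$, gives
\[
g(K)\le m\,g(K_j)+(m-1)(2^j-1)\le\nu\,\frac{r-3}{4}+\nu-2^j+1\le\nu\,\frac{r+1}{4}.
\]
This proves \eqref{eq:nu}.

If $N\le q+1$, the rational function field proves the proposition. Suppose that $N>q+1$. Then $N\ge r^{\ell+1}\ge rt$, so there is an integer $i\ge0$ with
\[
\frac r2<\frac{N}{2^it}\le r .
\]
Put $\nu=2^i\lceil N/(2^it)\rceil$. The odd part of $\nu$ is at most $r$, and
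\[
\frac Nt\le\nu\le\frac Nt+2^i\le\frac Nt\Bigl(1+\frac2r\Bigr).
\]
Since $t\ge\theta$, the field in \eqref{eq:nu} has at least $N$ rational places and genus at most $\kappa N$.
\end{proof}

\section{Symplectic codes and the class number criterion}\label{sec:codes}

In this section $q$ is any prime power.

\subsection{Stabilizer codes}

We equip $(\F_q^2)^n$ with the symplectic form
\[
\bigl\langle(\alpha_i,\beta_i)_i,\ (\alpha_i',\beta_i')_i\bigr\rangle=\sum_{i=1}^n(\alpha_i\beta_i'-\beta_i\alpha_i'),
\]
and write $C^\perp$ for the orthogonal complement of a subspace $C$. The \emph{weight} of a vector is the number of indices $i$ with $(\alpha_i,\beta_i)\ne(0,0)$.

A vector of $(\F_q^2)^n$ determines a generalized Pauli operator on $(\mathbb C^q)^{\otimes n}$, and orthogonal vectors determine commuting operators. A stabilizer code is a joint eigenspace of a commuting family of such operators. The only fact about quantum codes that we need is the following.

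\begin{lemma}[\cite{AK,KKKS}]\label{lem:stabilizer}
Let $C\subseteq(\F_q^2)^n$ be an $\F_q$-subspace of dimension $n-k$ with $C\subseteq C^\perp$. Suppose that every nonzero vector of $C^\perp$ has weight at least $d$. Then there is a pure stabilizer code of length $n$, dimension $q^k$ and minimum distance at least $d$.
\end{lemma}

\subsection{Counting erasure patterns by divisor classes}

For a divisor $G$ of a function field, $\cL(G)$ denotes its Riemann--Roch space.

\begin{proposition}\label{prop:symplectic}
Let $K/\F_q$ be a function field with at least $n+1$ rational places and with class number $h$. Let $k\ge0$ and $d\ge1$ be integers, and put $s=n+2-k-2d$. If $h\le q^s$, then there is a subspace $C$ as in Lemma~\ref{lem:stabilizer}.
\end{proposition}

\begin{proof}
The hypothesis gives $s\ge0$, so $k\le n$ and $d\le n$.

\emph{Step 1. A family of spaces of pairs of functions.}
Let $g$ be the genus of $K$. Let $P_0,P_1,\dots,P_n$ be distinct rational places, and put $D=P_1+\dots+P_n$. Choose a place $Q$ of degree
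\[
m>2g+n+k ,
\]
and denote its residue field by $\F_Q$. By the weak approximation theorem there is a differential $\omega$ that has a simple pole at $Q$ and a simple pole with residue $1$ at each of $P_1,\dots,P_n$. The divisor
\[
E=(\omega)+D+Q+kP_0
\]
has degree $2g-2+n+m+k$, and its support contains none of $P_1,\dots,P_n,Q$. Put
\[
G_1=\lfloor(\deg E)/2\rfloor\,P_0,\qquad G_2=E-G_1 .
\]
The degrees of $G_1$ and $G_2$ differ from $(\deg E)/2$ by at most $1/2$. By the choice of $m$,
\begin{equation}\label{eq:degrees}
n+2g-1\le\deg G_i<m\qquad(i=1,2).
\end{equation}

For an effective divisor $Z$ supported on $P_0,\dots,P_n$ and for $\lambda\in\F_Q$, define
\begin{align*}
V(Z)&=\cL(G_1-Z)\oplus\cL(G_2-Z),\\
V_\lambda(Z)&=\{(f_1,f_2)\in V(Z):\ f_2(Q)=\lambda f_1(Q)\}.
\end{align*}
The subspace $V_\lambda(Z)$ has codimension at most $m$ in $V(Z)$. So the Riemann--Roch theorem gives
\begin{equation}\label{eq:dimension}
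\dim V_\lambda(Z)\ge\deg E-2\deg Z+2-2g-m=n+k-2\deg Z .
\end{equation}

\emph{Step 2. The choice of $\lambda$.}
Let $\mathcal Z$ be the set of divisors $Z$ with $0\le Z\le D$ and $\deg Z=n-d+1$. For $Z\in\mathcal Z$, put
\[
\Lambda(Z)=\{\lambda\in\F_Q:\ V_\lambda(Z)\ne0\}.
\]
By \eqref{eq:degrees}, the divisors $G_i-Z$ have degree at least $2g-1$. Hence
\[
\dim V(Z)=m+n+k-2(n-d+1)=m-s .
\]
Again by \eqref{eq:degrees}, we have $\cL(G_i-Q)=0$. So the two entries of a nonzero pair $(f_1,f_2)\in V(Z)$ do not both vanish at $Q$, and the pair lies in $V_\lambda(Z)$ for at most one $\lambda$. Therefore
\begin{equation}\label{eq:bad}
|\Lambda(Z)|<q^{m-s}.
\end{equation}

We claim that $\Lambda(Z)$ depends only on the divisor class of $Z$. Suppose that $Z,Z'\in\mathcal Z$ and $Z'=Z+(u)$ with $u\in K^*$. The map $(f_1,f_2)\mapsto(uf_1,uf_2)$ is an isomorphism from $V(Z)$ onto $V(Z')$. The function $u$ is a unit at $Q$, so this map carries $V_\lambda(Z)$ onto $V_\lambda(Z')$ for every $\lambda$. This proves the claim.

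There are $h$ divisor classes of degree $n-d+1$. By the claim and \eqref{eq:bad},
\[
\Bigl|\bigcup_{Z\in\mathcal Z}\Lambda(Z)\Bigr|<h\,q^{m-s}\le q^m=|\F_Q| .
\]
We may thus fix $\lambda\in\F_Q$ such that
\begin{equation}\label{eq:vanishing}
V_\lambda(Z)=0\qquad\text{for all }Z\in\mathcal Z .
\end{equation}

\emph{Step 3. The code and its dual.}
Consider the evaluation map
\[
\ev\colon V_\lambda(0)\longrightarrow(\F_q^2)^n,\qquad
(f_1,f_2)\longmapsto\bigl(f_1(P_i),f_2(P_i)\bigr)_{1\le i\le n}.
\]
If $\ev(f_1,f_2)$ has weight less than $d$, then $(f_1,f_2)\in V_\lambda(Z)$ for some $Z\in\mathcal Z$, and so $(f_1,f_2)=0$ by \eqref{eq:vanishing}. Hence $\ev$ is injective, and every nonzero vector in its image has weight at least $d$. Put
\[
C=\ev\bigl(V_\lambda(kP_0)\bigr)\ \subseteq\ C'=\ev\bigl(V_\lambda(0)\bigr).
\]
By \eqref{eq:dimension}, we have $\dim C\ge n-k$ and $\dim C'\ge n+k$.

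Let $(f_1,f_2)\in V_\lambda(kP_0)$ and $(f_1',f_2')\in V_\lambda(0)$, and put $w=f_1f_2'-f_2f_1'$. Then $w\in\cL(E-kP_0)$, and
\[
w(Q)=f_1(Q)\cdot\lambda f_1'(Q)-\lambda f_1(Q)\cdot f_1'(Q)=0 .
\]
So $w$ lies in $\cL(E-kP_0-Q)=\cL((\omega)+D)$. The differential $w\omega$ therefore has at most simple poles at $P_1,\dots,P_n$ and no other poles. The residue theorem gives
\[
\bigl\langle\ev(f_1,f_2),\ev(f_1',f_2')\bigr\rangle=\sum_{i=1}^nw(P_i)=0 .
\]
Thus $C'\subseteq C^\perp$. Since $\dim C+\dim C'\ge2n$, we conclude that $C'=C^\perp$ and $\dim C=n-k$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:criterion}}

Put
\[
d=\Bigl\lfloor\frac{n+2-k-\lceil\log_qh\rceil}{2}\Bigr\rfloor .
\]
Then
\[
k+2d\ge n+1-\lceil\log_qh\rceil\ge n-\log_qh ,
\]
so it suffices to show that $d_q(n,k)\ge d$. This is clear if $d\le0$. If $d\ge1$, then $n+2-k-2d\ge\log_qh$, and the assertion follows from Proposition~\ref{prop:symplectic} and Lemma~\ref{lem:stabilizer}.\qed

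\section{New lower bounds for stabilizer codes of prime dimension}\label{sec:bounds}

\subsection{The proofs of the main results}

\begin{lemma}\label{lem:constant}
Let $c'>e/4$. For every sufficiently large odd $q$ there is an admissible pair $(r,\ell)$ for which the number $\kappa$ in \eqref{eq:kappa} satisfies
\[
\kappa\log_2q\le c' .
\]
For $c'=0.91$ this holds for all odd $q\ge2^{2^{17}}$.
\end{lemma}

\begin{proof}
Fix $\ell\ge3$ with $(1-1/\ell)^{-\ell}<4c'$. Let $r$ be the largest integer such that $2^{b(r,\ell)}r^{r+\ell}\le q$. Then $r\to\infty$ as $q\to\infty$. Since $\ell-1\ge2$, we have $(r+\ell)\log_2r=o(r^{\ell-1})$. By Lemma~\ref{lem:index} and the maximality of $r$,
\[
\log_2q=(1+o(1))\,\frac{r^{\ell-1}}{\ell-1}.
\]
In \eqref{eq:parameters} the term $(2r+1)\tau^2$ tends to zero, so
\[
\theta=(1+o(1))\Bigl(1-\frac1\ell\Bigr)^{\ell}\frac{r^\ell}{\ell-1}.
\]
Hence $(r,\ell)$ is admissible for large $q$, and
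\begin{equation}\label{eq:limit}
\kappa\log_2q\longrightarrow\frac14\Bigl(1-\frac1\ell\Bigr)^{-\ell}<c' .
\end{equation}

For the explicit statement, take $\ell=3$ and define $r$ in the same way. We have
\[
b(500,3)+503\log_2500<125750+4527<2^{17},
\]
so $r\ge500$. For such $r$,
\[
\theta=\frac4{27}r^3-\frac23r(2r+1)\ge0.145\,r^3,
\qquad\text{and therefore}\qquad
\kappa\le\frac{1.735}{r^2}.
\]
The maximality of $r$ gives
\[
\log_2q<\frac{(r+1)(r+4)}2+(r+4)\log_2(r+1)\le0.524\,r^2 .
\]
Thus $\kappa\log_2q\le1.735\cdot0.524<0.91$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n\le q$, we apply Theorem~\ref{thm:criterion} to $\F_q(x)$, which has class number $1$.

Let $n>q$, and choose $c'$ with $e/4<c'<c$. If $q$ is large, Lemma~\ref{lem:constant} and Proposition~\ref{prop:allN} provide a function field with at least $n+1$ rational places and genus
\[
g\le\frac{c'(n+1)}{\log_2q}.
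\]
By Weil's theorem its class number satisfies $h\le(\sqrt q+1)^{2g}$. Therefore
\[
\log_qh\le g\Bigl(1+\frac2{\sqrt q\,\ln q}\Bigr)
\le c'\Bigl(1+\frac1q\Bigr)\Bigl(1+\frac2{\sqrt q\,\ln q}\Bigr)\frac n{\log_2q}.
\]
For large $q$ the right-hand side is at most $cn/\log_2q$. In particular this is so for $c'=0.91$, $c=0.92$ and $q\ge2^{2^{17}}$. Theorem~\ref{thm:criterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GV}]
Suppose that Theorem~\ref{thm:main} holds for $p$ with the constant $c$, and put
\[
\delta=\frac12\Bigl(1-R-\frac c{\log_2p}\Bigr).
\]
Then $d_p(n,\lfloor Rn\rfloor)\ge\delta n$ for all $n$. It remains to show that $\delta>\delta_{\GV}(p,R)$. When $0<\delta<1/2$, this is equivalent to $R_{\GV}(p,\delta)<R$. By \eqref{eq:GV},
\[
R_{\GV}(p,\delta)=R+\frac{c-H(\delta)-\delta\log_2(1-p^{-2})}{\log_2p}
\le R+\frac{c+p^{-2}-H(\delta)}{\log_2p}.
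\]
So it is enough to have $H(\delta)>c+p^{-2}$.

Take $c=0.68$, which is larger than $e/4$. If $R\le0.63$ and $p$ is large, then $0.18\le\delta<1/2$, and $H(\delta)\ge H(0.18)>0.68007$. This proves the first assertion.

For the second assertion take $c=0.92$. If $R\le0.3$ and $p>2^{2^{17}}$, then $0.34\le\delta<1/2$, and $H(\delta)\ge H(0.34)>0.924$.
\end{proof}

\begin{remark}
A pure $[[n,0,d]]_p$ code is a state of $n$ parties whose reductions to any $d-1$ parties are maximally mixed. Such uniform states were studied asymptotically in \cite{FJXY}. At rate zero, \eqref{eq:GVbound} gives stabilizer states with
\[
\frac dn\approx\frac12-\frac{1}{2\log_2p}
\]
for large $p$. Theorem~\ref{thm:main} gives stabilizer states with
\[
\frac dn\ge\frac12-\frac{0.34}{\log_2p}
\]
for every number $n$ of parties.
\end{remark}

\subsection{Comparison with the earlier bounds}

For large $q$, the bounds above all have the form
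\[
R\ge1-2\delta-\frac{\gamma+o(1)}{\log_2q},
\]
and they differ in the constant $\gamma$. The quantum Gilbert--Varshamov bound has $\gamma=H(\delta)\le1$. This is the cost of a union bound over the $\binom n{d-1}$ erasure patterns. In Step~2 of Proposition~\ref{prop:symplectic}, linearly equivalent patterns exclude the same values of $\lambda$. The union bound therefore runs over only $h$ classes, and for our function fields $h\le2^{(e/4+o(1))n}$. This gives $\gamma=e/4$.

Both parts of the construction are needed to get below $1$. Inserting the function fields of Section~\ref{sec:towers} into \eqref{eq:FLX} gives only $\gamma=e/2>1$. In the other direction, if the Frobenius relations are placed only in the Frattini subgroup, the corresponding constant is the value of the limit in \eqref{eq:limit} at $\ell=2$, which is exactly $1$. Relations of Zassenhaus degree $3$ already give $27/32$.

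\end{document}
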